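\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\p}{\partial}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pt}[1]{\mathsf{#1}}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\im}{Im}

\keywords{Darboux transformations, completeness of Wronskian formulae, periodic Schr\"odinger operators, commuting operators, polynomial first integrals}
\subjclass{Primary 37K35, Secondary 35J10, 37J35}

\begin{document}

\title[Completeness of Wronskian Formulae in All Dimensions]{Completeness of Darboux Wronskian Formulae for Periodic Schr\"odinger Operators in All Dimensions}
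\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wronskian formulae transform a Schr\"odinger operator in several variables when one of the variables separates. We ask what other Darboux transformations exist when the potentials are real, smooth and periodic. We prove that in every dimension $n\ge3$, and for transformations of every order, there is only one other source: an explicit family of non-separable elliptic potentials in two variables. The same holds for $n=2$ if the transformation preserves all energy levels. The proof also shows that a potential on a flat torus which does not separate has no polynomial first integral independent of the energy.
\end{abstract}
\maketitle

\section{Introduction}

A Darboux transformation is a differential substitution $M$ which takes solutions of one linear equation to solutions of another. It is expressed by an intertwining relation
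\begin{equation}\label{eq:main}
 N L=L_1M .
\end{equation}
The basic question is whether the classical Wronskian formulae account for all such relations.

For ordinary operators and $N=M$ they do, see \cite{Crum,AMS}. For $L=D_xD_y+aD_x+bD_y+c$, Shemyakova proved completeness in total order two \cite{Sh13}. She then factored transformations of any order into Wronskian and Laplace transformations, provided that the Laplace chain is long enough \cite{Sh20}. For general operators in more variables, the transformations of order one have been classified \cite{HS}. The general classification, with and without the condition $N=M$, is posed as Problems 1 and 2 in \cite{Sh20}.

In this paper we consider the Schr\"odinger operators
\[
 L=-\Delta+V,\qquad L_1=-\Delta+V_1
\]
in any number of variables. If $V$ is a sum of functions of orthogonal groups of variables, a Wronskian formula can be applied to each summand that depends on a single variable. Transformations of other kinds are known. They include the shift operators of Calogero--Moser systems and their deformations \cite{CFV} and the second-order intertwiners of \cite{INNN}. For $V=0$ and $N=M$, Berest and Veselov showed that the singularities of $V_1$ lie on hyperplanes \cite{BV}. These works deal mainly with singular or complex potentials. For regular potentials, to our knowledge, no classification in arbitrary order was available.

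Our main result (Theorem~\ref{thm:complete}) treats real smooth periodic potentials, with no condition on the order or the coefficients of $M$. After an orthogonal separation of variables, $V_1$ is obtained from $V$ by one-dimensional Wronskian formulae and by translations of summands from one exceptional family. This family is given in Theorem~\ref{thm:exc}, together with a transformation of order two. Over $\C$ it consists of elliptic Calogero--Moser operators of deformed type $BC(1,1)$, compare \cite{CEO,SV}. We have not found its nonsingular real form in the literature. One of its coupling parameters is never an integer, so it does not conflict with the non-existence of a two-dimensional Lam\'e equation \cite{FKT}.

The second result (Theorem~\ref{thm:integrals}) concerns commuting operators and their classical limit. A well-known conjecture states that a smooth potential on a flat two-dimensional torus has a polynomial first integral independent of the energy only if it separates. As far as we know, it had been proved for trigonometric polynomials \cite{KT} and for integrals of degree at most five \cite{Bialy,DK,Mironov}. We prove it for all degrees and in all dimensions. The quantum analogue fails exactly for the exceptional family.

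Several ingredients have precedents. The restrictions on the Fourier spectrum in Sec.~\ref{sec:waves} follow the perturbation method of \cite{KT,DK}. The equations at a pole are the locus equations of \cite{CFV}, and the reflection symmetry forced by a non-integer coupling goes back to Taniguchi \cite{Tan}. We prove the versions that we need.

The paper is organized as follows. Sec.~\ref{sec:exc} constructs the exceptional transformation. Sec.~\ref{sec:norm} replaces a transformation by a symmetry of $L$. In Sec.~\ref{sec:waves} we show that the relevant part of $V$ is a finite sum of plane waves, and that interacting waves are meromorphic. Their poles are studied in Sec.~\ref{sec:poles}. Since $V$ is real and nonsingular, the imaginary parts of the poles form a line arrangement with a centrally symmetric cell. In Sec.~\ref{sec:lines} this forces the exceptional family. Waves without poles are excluded in Sec.~\ref{sec:entire}, and the main theorems are proved in Sec.~\ref{sec:all}.

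\section{Preliminaries}

A \emph{potential} is a real $C^\infty$ function on $\R^n$, periodic with respect to a lattice of rank $n$. The potentials $V$ and $V_1$ have a common lattice. Its \emph{spectrum} is the set of $q\ne0$ for which the coefficient $\hat V(q)$ of $e^{iq\cdot x}$ is nonzero. Unless stated otherwise, $n\ge3$.

\begin{definition}
A \emph{Darboux transformation} from $L$ to $L_1$ is a pair of differential operators $M,N$ with smooth complex coefficients on $\R^n$ such that \eqref{eq:main} holds and $M$ is not a left multiple of $L$.
\end{definition}

We recall the one-dimensional theorem, see \cite{Crum,AMS}.

\begin{thrm}[Darboux, Crum]\label{thm:crum}
Let $\ell=-\p_s^2+u$ and $\tilde\ell=-\p_s^2+\tilde u$. A nonzero differential operator $M$ with $\tilde\ell M=M\ell$ exists if and only if
\[
 \tilde u=u-2\bigl(\ln \Wr(\varphi_1,\dots,\varphi_k)\bigr)'',
\]
where the $\varphi_i$ span an $\ell$-invariant space and have a nowhere vanishing Wronskian. One may take $M\psi=\Wr(\varphi_1,\dots,\varphi_k,\psi)/\Wr(\varphi_1,\dots,\varphi_k)$.
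\end{thrm}

In this case we call $\tilde u$ a \emph{Wronskian transform} of $u$.

To treat the quantum and classical problems together, fix $\hbar\in\{0,1\}$. A \emph{symbol} is a polynomial in $p\in\C^n$ with coefficients smooth in $x$. Put
\[
 F\circ G=\sum_\mu\frac{\hbar^{|\mu|}}{\mu!}\,\p_p^\mu F\,\p_x^\mu G,\qquad
 \{F,G\}=\frac{F\circ G-G\circ F}{\hbar},\qquad H=p^2-V .
\]
For $\hbar=1$ this is the composition of the operators $F(x,\p)$, and $H=-L$. For $\hbar=0$ the bracket is understood as the Poisson bracket. Let $\cN=\{p\in\C^n: p^2=0\}$. This cone is irreducible because $n\ge3$.

\begin{definition}
A \emph{symmetry} of $H$ is a periodic symbol $F$, not a left multiple of $H$, such that $\{H,F\}=G\circ H$ for some symbol $G$.
\end{definition}

\section{Existence of an Exceptional Transformation}\label{sec:exc}

Let $\dn$ be the Jacobi function of modulus $k\in(0,1)$, with quarter periods $K$ and $iK'$. Put $\Lambda=2K\Z+2iK'\Z$ and $w=\dn'/\dn$. The function $w$ is odd, $\Lambda$-periodic, and real and smooth on $\R$. It satisfies
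\begin{gather*}
 w(z+K)=-w(z),\qquad w'(0)=-k^2,\qquad w''=2w^3-2(2-k^2)w,\\
 w^2+w'=2-k^2-2\dn^2=2\wp(z-iK')+\mathrm{const},
\end{gather*}
where $\wp$ has the lattice $\Lambda$. Its poles $z_0$ are simple. The residue is $\epsilon=-1$ on $iK'+\Lambda$ and $\epsilon=1$ on $K+iK'+\Lambda$. Moreover $w(z)w(z-z_0)=-\epsilon k^2$, so $w$ is odd about each pole.

For $0<\theta<\pi/4$ let $\alpha=(\sin\theta,\cos\theta)$, $\beta=(\sin\theta,-\cos\theta)$ and $\rho=\alpha\cdot\beta=-\cos2\theta$. For $x\in\R^2$ put
\[
 s=\alpha\cdot x,\quad t=\beta\cdot x,\quad a=w(s),\quad b=w(t),\quad w_\pm=w\Bigl(\frac{s\pm t}2\Bigr),\quad \Psi=\frac{w_+^2+w_-^2}2,
\]
\begin{equation}\label{eq:exc}
 v_\pm=a^2+b^2\pm(a'+b')-\frac{\rho}{2(1+\rho)}\,w_+^2+\frac{\rho}{2(1-\rho)}\,w_-^2 .
\end{equation}
These are real, smooth and doubly periodic functions, and $v_-(s,t)=v_+(s+K,t+K)$. Each is a sum of four plane waves in different directions, so the variables do not separate.

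\begin{definition}
A potential on a plane is \emph{exceptional} if, in some orthonormal coordinates, it equals $\lambda^2v_+(\lambda x+x_0)+\mathrm{const}$ with real $\lambda\neq0$ and $x_0$. Its \emph{partner} is obtained by replacing $v_+$ with $v_-$.
\end{definition}

\begin{thrm}\label{thm:exc}
Let $\p_\alpha=\alpha\cdot\nabla$, $\p_\beta=\beta\cdot\nabla$ and
\[
 M=\p_\alpha\p_\beta-a\p_\beta-b\p_\alpha+D,\qquad
 D=ab+\frac\rho2\bigl(\Psi+2-k^2-a^2-a'-b^2-b'\bigr).
\]
Then $(-\Delta+v_-)M=M(-\Delta+v_+)$.
\end{thrm}

\begin{proof}
We have $\p_\alpha=\p_s+\rho\p_t$, $\p_\beta=\p_t+\rho\p_s$ and $\Delta=\p_s^2+2\rho\p_s\p_t+\p_t^2$. In the difference of the two sides, the terms of order two and higher cancel. The terms of order one cancel because
\[
 2D_t=a''+2(a'+b')a-\p_\alpha v_+,\qquad 2D_s=b''+2(a'+b')b-\p_\beta v_+ .
\]
The remaining term is $-\Delta D-2(a'+b')D-\p_\alpha\p_\beta v_++a\p_\beta v_++b\p_\alpha v_+$. By the equation for $w''$ it equals $-\rho\mathcal E$, where
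\[
 \mathcal E=\p_s\bigl(a(\Psi-b^2)\bigr)+\p_t\bigl(b(\Psi-a^2)\bigr).
\]

If $z_0$ is a pole of $w$ with residue $\epsilon$, then
\begin{equation}\label{eq:Psi}
 \Psi(z_0,t)=b^2-\epsilon b' .
\end{equation}
Indeed, both sides are elliptic in $t$, with principal part $2/(t-t_0)^2$ at each $t_0\in z_0+\Lambda$ and no other poles. Both equal $\epsilon k^2$ at $t=0$.

For generic $t$, the function $\mathcal E$ is elliptic in $s$. At $s=z_0$ its principal part is $-(\epsilon(\Psi(z_0,t)-b^2)+b')/(s-z_0)^2$, which vanishes by \eqref{eq:Psi}. The other possible poles are at $\sigma:=s\pm t-2z_0=0$. There $\Psi=2/\sigma^2+O(1)$ and $a=\mp b+\sigma b'\mp\sigma^2b''/2+\cdots$. The singular part of $\mathcal E$ is
\[
 (2b'\mp\sigma b'')\,\frac2{\sigma^2}-\Bigl(\sigma b'\mp\frac{\sigma^2b''}2\Bigr)\frac4{\sigma^3}=0 .
\]
So $\mathcal E$ does not depend on $s$, and by symmetry it does not depend on $t$. It is a divergence of periodic functions, hence zero.
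\end{proof}

\section{Normalization of Darboux Transformations}\label{sec:norm}

\subsection{Reduction modulo the operator}

Fix a unit vector $\alpha$ and orthonormal coordinates $(s,t)$ with $s=\alpha\cdot x$ and $t\in\R^{n-1}$. Call a symbol \emph{reduced} if its degree in $p_s$ is at most one. Modulo left multiples of $H$, every symbol is congruent to a unique reduced one. The principal part of a nonzero reduced symbol does not vanish identically on $\cN$, and its restriction to $\cN$ does not depend on $\alpha$.

\begin{lem}\label{lem:finite}
Let $f$ be reduced and homogeneous in $p$, and let $p\cdot\p_xf\equiv R \pmod{p^2}$. There is an integer $J$, depending only on the degree, such that all $x$-derivatives of order $J$ of the coefficients of $f$ are constant linear combinations of derivatives of the coefficients of $R$. In particular, if $R=0$, then $f$ is a polynomial in $x$ of degree less than $J$.
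\end{lem}

\begin{proof}
The map $f\mapsto p\cdot\p_xf \bmod p^2$ is a matrix operator with constant coefficients. Its symbol is multiplication by $p\cdot\xi$ in the domain $\C[p]/(p^2)$, so it is injective for every complex $\xi\ne0$. By the Nullstellensatz, its maximal minors generate an ideal containing all monomials of some degree $J$. Now apply Cramer's rule.
\end{proof}

\subsection{From transformations to symmetries}

\begin{lem}\label{lem:periodic}
If there is a Darboux transformation from $L$ to $L_1$, then there is one with periodic coefficients whose principal symbol $m(p)$ is independent of $x$ and nonzero on $\cN$. Both $L$ and $L_1$ then have symmetries with principal symbol $m\bar m$, where $\bar m$ has the conjugate coefficients.
\end{lem}

\begin{proof}
By \eqref{eq:main}, the principal symbol of a reduced $M$ satisfies $p\cdot\p_xm\equiv0\pmod{p^2}$. By Lemma~\ref{lem:finite}, the reduced $M$ of bounded order form a finite-dimensional space, on which the lattice acts by commuting unipotent maps. So there is a nonzero periodic $M$. Its principal symbol is a periodic polynomial in $x$, hence constant, and $N$ has the same principal symbol. Taking adjoints gives $LN^*=M^*L_1$. Therefore $LN^*M=M^*NL$ and $L_1MN^*=NM^*L_1$. Up to sign, $N^*M$ and $MN^*$ are the required symmetries.
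\end{proof}

\subsection{The equations for a symmetry}

From here to the end of Sec.~\ref{sec:entire} we fix $\hbar$, $V$ and a reduced symmetry $F$ of order $d$. Write $F=\sum F_j$ and $G=\sum G_j$, where $F_j$ and $G_j$ are homogeneous of degrees $d-j$ and $d-1-j$. Then
\begin{equation}\label{eq:rec}
 2p\cdot\p_xF_j-p^2G_j=-\hbar\Delta F_{j-1}-\nabla V\cdot\p_pF_{j-2}-VG_{j-2}+\cdots .
\end{equation}
The dots stand for products of derivatives of $V$ with $p$-derivatives of $F_i$ and $G_i$, $i<j-2$. By Lemma~\ref{lem:finite}, $F_0=m$ and $F_1$ are independent of $x$, and $G_0=G_1=0$.

We also use a second form of the equations. Write $F=A+Bp_s$, where $A$ and $B$ do not contain $p_s$. Write $V=u(s)+W$ and $T=p_t^2-W$. Reducing $\{H,F\}$ modulo $H$ gives
\begin{align}
 2uB'+u'B+\hbar A''+\{T,A\}-2B'\circ T-B\circ T'&=0,\label{eq:AB1}\\
 2A'+\hbar B''+\{T,B\}&=0,\label{eq:AB2}
\end{align}
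where the prime denotes $\p_s$. Accordingly $F_j=A_j+B_jp_s$.

\section{Plane Waves and Their Analytic Continuation}\label{sec:waves}

Let $\cC$ be the set of real $q\ne0$ such that $q\cdot\p_pm$ vanishes on $\cN\cap q^\perp$. It depends only on $m|_\cN$. For $q\in\cC$ write
\begin{equation}\label{eq:div}
 q\cdot\p_pm=(p\cdot q)\,m_q+p^2\,\tilde m_q
\end{equation}
with $m_q$ reduced. Equation \eqref{eq:rec} for $j=2$ shows that the spectrum of $V$ lies in $\cC$, and that for $q\neq0$
\begin{equation}\label{eq:F2}
 \hat F_2(q)=-\tfrac12\hat V(q)\,m_q,\qquad \hat G_2(q)=i\hat V(q)\,\tilde m_q .
\end{equation}

Let $E_1,\dots,E_r$ be the maximal subspaces $E\subset\R^n$ of dimension at least two such that $m|_\cN$ is $SO(E)$-invariant. They are pairwise orthogonal, since for non-orthogonal $E$ and $E'$ the groups $SO(E)$ and $SO(E')$ generate $SO(E+E')$.

\begin{lem}\label{lem:cone}
Outside $\bigcup E_i$, the set $\cC$ consists of finitely many lines. They are orthogonal to all the $E_i$.
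\end{lem}

\begin{proof}
Let $X$ be a component of positive dimension of the Zariski closure of $\cC$ in $\mathbb P^{n-1}$. Its real points are dense, so it spans the complexification $E_\C$ of a real subspace. Relation \eqref{eq:div} is solvable for all $q\in X$, because the linear map $(m_q,\tilde m_q)\mapsto(p\cdot q)m_q+p^2\tilde m_q$ has constant rank.

Choose an irreducible curve $X_1\subset X$ which spans $E_\C$ and is not contained in the null quadric. For generic $p\in\cN$ the hyperplane $p^\perp$ meets $X_1$ transversally. If $E\ne\R^n$, this holds because $p^\perp\cap E_\C$ is a generic hyperplane of $E_\C$. If $E=\R^n$, it holds because, by biduality, the dual variety of $X_1$ is not the dual of the null quadric. A transversal hyperplane section of $X_1$ spans $p^\perp\cap E_\C$. So $dm(p)$ vanishes on this space, which is the tangent space to the $SO(E_\C)$-orbit of $p$. Hence $E$ lies in some $E_i$.

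The remaining components are finitely many lines. They are permuted by the connected group $SO(E_i)$, so each is fixed and is orthogonal to $E_i$.
\end{proof}

Grouping the Fourier terms, we obtain
\begin{equation}\label{eq:decomp}
 V=\mathrm{const}+\sum_iV_i+\sum_{\alpha\in\cA}u_\alpha(\alpha\cdot x).
\end{equation}
Here $V_i$ depends only on the projection of $x$ to $E_i$. The set $\cA$ is a finite set of pairwise non-parallel unit vectors orthogonal to the $E_i$; their signs may be changed at will. The \emph{waves} $u_\alpha$ are nonzero real periodic functions of mean zero. Let $U_\alpha$ be the primitive of $u_\alpha$ with mean zero. Two distinct elements of $\cA$ are \emph{neighbours} if they are not orthogonal. A direction that has a neighbour is \emph{interacting}.

\begin{lem}\label{lem:quad}
Let $P$ be a plane spanned by two elements of $\cA$. There are finitely many unit vectors $\gamma\in P$ and smooth periodic functions $Y_\gamma$ such that
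\begin{equation}\label{eq:quad}
 \sum_{\{\alpha,\beta\}\subset\cA\cap P}c_{\alpha\beta}\,U_\alpha(\alpha\cdot x)\,U_\beta(\beta\cdot x)=\sum_\gamma Y_\gamma(\gamma\cdot x),\qquad
 c_{\alpha\beta}=\frac{\alpha\cdot\beta}{1-(\alpha\cdot\beta)^2}.
\end{equation}
\end{lem}

\begin{proof}
Take $q\in P$ outside $\cC$ and outside the other planes spanned by elements of $\cA$. This excludes finitely many lines. If $q=q_1+q_2$ with $q_1,q_2$ in the spectrum, then $q_1$ and $q_2$ lie along two different elements of $\cA\cap P$. By \eqref{eq:rec}, $\hat F_3(q)=0$. So \eqref{eq:rec} for $j=4$ and \eqref{eq:F2} give
\[
 \sum_{q_1+q_2=q}\hat V(q_1)\hat V(q_2)\bigl(q_1\cdot\p_pm_{q_2}-2\tilde m_{q_2}\bigr)=0\qquad\text{on }\cN\cap q^\perp .
\]
Differentiate \eqref{eq:div} for $q_2$ along $q_1$, and use $p\cdot q_1=-p\cdot q_2$. The bracket becomes
\[
 \frac{(q_1\cdot\p_p)(q_2\cdot\p_p)m}{p\cdot q_2}-\frac{(q_1\cdot q_2)\,q_2\cdot\p_pm}{(p\cdot q_2)^2}.
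\]
Adding the same expression with $q_1$ and $q_2$ exchanged gives $-(q_1\cdot q_2)(q\cdot\p_pm)/(p\cdot q_1)^2$.

Choose $p\in\cN\cap q^\perp$ with $q\cdot\p_pm\ne0$ and $p\notin P^\perp$. Then $(p\cdot q_1)^2$ is a fixed nonzero multiple of $|q_1\wedge q_2|^2$. Hence $\sum\hat V(q_1)\hat V(q_2)(q_1\cdot q_2)/|q_1\wedge q_2|^2=0$. This says that the left side of \eqref{eq:quad} has zero Fourier coefficient at $q$.
\end{proof}

Let $\alpha$ have a neighbour in $P$, and let $(s,t)$ be orthonormal coordinates on $P$ with $s=\alpha\cdot x$. The terms of \eqref{eq:quad} containing $U_\alpha$ are $U_\alpha S$, where $S=\sum_\beta c_{\alpha\beta}U_\beta$. All terms are periodic in $t$. Take the coefficient of $e^{i\tau t}$ for some $\tau\ne0$ with $S_\tau\ne0$:
\begin{equation}\label{eq:star}
 S_\tau(s)\,U_\alpha(s)=e(s)-\Bigl(\sum_{\beta,\gamma\ne\alpha}c_{\beta\gamma}U_\beta U_\gamma\Bigr)_\tau .
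\end{equation}
A plane wave in a direction other than $\alpha$ contributes a single exponential in $s$. So $S_\tau$ and $e$ are finite sums of exponentials with real frequencies.

\begin{thrm}\label{thm:mero}
If $\alpha$ is interacting, then $U_\alpha$ extends to a meromorphic function on $\C$.
\end{thrm}

\begin{proof}
We first prove analyticity near $\R$. Fix one relation \eqref{eq:star} for each interacting $\alpha$. Up to an exponential factor, $S_\tau$ is a polynomial in $e^{i\omega s}$, where $\omega\Z$ is the set of frequencies of the dual lattice along $\alpha$. Let $J$ exceed the degrees of these polynomials. For $0\le\delta\le1$ and $R>0$ put
\[
 X(\delta)=\max_\alpha\sup_\xi|\hat U_\alpha(\xi)|\,(1+|\xi|)^Je^{\delta\min(|\xi|,R)},
\]
where $\alpha$ runs over the interacting directions. This is finite and continuous in $\delta$.

The coefficient of $e^{i\xi s}$ in the last term of \eqref{eq:star} is a sum of boundedly many products $\hat U_\beta(\xi')\hat U_\gamma(\xi'')$. In each of them $|\xi|\le|\xi'|+|\xi''|$. Since $\tau$ is fixed, both $1+|\xi'|$ and $1+|\xi''|$ are comparable with $1+|\xi|$. So the Fourier coefficients of $S_\tau U_\alpha$ are at most $C(1+X^2)(1+|\xi|)^{-2J}e^{-\delta\min(|\xi|,R)}$.

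Now divide by the factors $e^{i\omega s}-\zeta$ of $S_\tau$. If $|\zeta|\ne1$, this is convolution with an exponentially decaying sequence, and it preserves the bound for small $\delta$. If $|\zeta|=1$, the coefficients of the quotient are sums over tails, and one power of $1+|\xi|$ is lost. Thus for small $\delta$ and any $\xi_0>0$,
\[
 X(\delta)\le\max\bigl(e^{\delta\xi_0}X(0),\ C(1+X(\delta)^2)/\xi_0\bigr),
\]
with $C$ independent of $\delta$, $R$ and $\xi_0$. Choose $\xi_0$ with $C(1+4X(0)^2)/\xi_0<2X(0)$, and then a small $\delta_0>0$ with $e^{\delta_0\xi_0}<2$. By continuity, $X(\delta_0)<2X(0)$ for all $R$. So the interacting $U_\alpha$ are holomorphic in a strip, and hence so are the $Y_\gamma$.

Let $\lambda<1$ bound $|\gamma\cdot\gamma'|$ for distinct directions in any one relation \eqref{eq:quad}. Suppose that all these functions are meromorphic for $|\im s|<\varrho$. Take $x=s\alpha+t\alpha^\perp$ with $|\im s|<\varrho/\lambda$ and $t$ near $\R$. There all the functions in directions other than $\alpha$ are meromorphic. Applying $\p_t$ to \eqref{eq:quad} removes $Y_\alpha$ and expresses $U_\alpha\p_tS$ through these functions. Since $\p_tS\not\equiv0$, the function $U_\alpha$ extends to $|\im s|<\varrho/\lambda$. Then \eqref{eq:quad} extends each $Y_\gamma$ in the same way. Repeating this proves the theorem.
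\end{proof}

\section{Poles of the Waves and Corresponding Equations}\label{sec:poles}

Call an interacting direction $\alpha$ \emph{polar} or \emph{entire} according as $u_\alpha$ has poles or not. The poles are not real, occur in conjugate pairs, and have no residues. If $c$ is a pole, then $\{\alpha\cdot x=c\}$ is a \emph{polar hyperplane}. If $u_\alpha=g/(s-c)^2+O(1)$, then $g$ is its \emph{charge}.

\begin{lem}\label{lem:force}
On a polar hyperplane $\alpha\cdot x=c$, for every plane $P$ spanned by $\alpha$ and another element of $\cA$,
\begin{equation}\label{eq:force}
 \sum_{\beta\in\cA\cap P,\ \beta\ne\alpha}(\alpha\cdot\beta)\,u_\beta'(\beta\cdot x)=0 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:quad}, $U_\alpha\p_tS$ is holomorphic at generic points of $s=c$. So $\p_tS$ vanishes there, and so does $\p_t^2S$. This is \eqref{eq:force}.
\end{proof}

Let $E$ be the span of a class of interacting directions connected by the neighbour relation. By \eqref{eq:rec} and Lemma~\ref{lem:finite}, the $F_j$ are obtained from $V$ by successive quadratures in the variables of $E$, the other variables being smooth parameters. Hence $F$ continues along every path in $E_\C$ that avoids the polar hyperplanes. Near a generic point of such a hyperplane $s=c$, its coefficients are polynomials in $\log(s-c)$ with coefficients meromorphic in $s$.

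\begin{definition}
A polar hyperplane with normal $\alpha$ is a \emph{mirror} if the reflection in it permutes the functions $u_\beta(\beta\cdot x)$, $\beta\ne\alpha$, up to additive constants.
\end{definition}

\begin{lem}\label{lem:pole}
Suppose that the polar hyperplane $s=\alpha\cdot x=c$ is not a mirror. Then $\hbar=1$, the pole is double with charge $l(l+1)$ for an integer $l\ge1$, and
\begin{equation}\label{eq:locus}
 \p_s^{2j-1}\Bigl(V-\frac{l(l+1)}{(s-c)^2}\Bigr)\Big|_{s=c}=0,\qquad 1\le j\le l .
\end{equation}
Moreover, $F$ has no monodromy around this hyperplane.
\end{lem}

\begin{proof}
Shift $s$ so that $c=0$, and use \eqref{eq:AB1} and \eqref{eq:AB2} with $u=u_\alpha$.

\emph{Step 1.} Suppose that $B\to0$ as $s\to0$. Then $B_0=0$, so $m$ does not contain $p_s$, and $m_q$ does not contain $p_s$ if $q\parallel\alpha$ or $q\perp\alpha$. Write a neighbour as $\beta=\alpha\cos\phi+\tau\sin\phi$ with a unit vector $\tau\perp\alpha$. On $\cN$,
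\[
 m_\beta=\frac{\tau\cdot\p_pm}{\tau\cdot p+p_s\cot\phi}.
\]
Here $\tau\cdot\p_pm\ne0$, since otherwise the plane of $\alpha$ and $\beta$ would lie in $\cC\cup\{0\}$.

Since $B_2\to0$, formula \eqref{eq:F2} shows that the part of $\sum_\beta u_\beta m_\beta$ which is odd in $p_s$ is constant along $s=0$. Terms with non-parallel $\tau$ are periodic functions of non-proportional linear forms, so this holds for each $\tau$ separately. The functions $1/(\tau\cdot p+\lambda p_s)$ with different $\lambda$ are linearly independent on $\cN$. Hence on $s=0$ each $u_\beta$ agrees, up to a constant, with the wave in the reflected direction. So the hyperplane is a mirror, contrary to the hypothesis.

\emph{Step 2.} Therefore $B=s^e(\log s)^j\hat B+\cdots$ with $e\le0$ and $\hat B\ne0$. Let $u=gs^{-k}+\cdots$, $k\ge2$. By \eqref{eq:AB2}, $A'=-\hbar B''/2+O(s^e)$ up to logarithms. The leading terms of \eqref{eq:AB1} give
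\[
 (2e-k)g\,s^{e-k-1}-\tfrac12\hbar^2e(e-1)(e-2)\,s^{e-3}=o(s^{e-k-1}).
\]
So $\hbar=1$, $k=2$ and $g=l(l+1)$, where $l=-e/2>0$.

\emph{Step 3.} Pass to formal series in $t$ at a point where $\hat B\ne0$. Write $V=gs^{-2}+\sum_{i\ge0}V_{(i)}s^i$. Let $\mathcal S$ be the space of solutions of $L\psi=0$ in $s^{-l}\C[[t]]((s))[\log s]$. It is spanned by the solutions
\[
 \psi_f=s^{l+1}(f+\cdots),\qquad \chi_f=s^{-l}(f+\cdots)+\psi_{\mathcal Pf}\log s,\qquad f\in\C[[t]].
\]
Up to a nonzero constant, the differential operator $\mathcal P$ is the right side, at $i=2l+1$, of the recursion
\begin{equation}\label{eq:frob}
 i(2l+1-i)f_i=\Delta_tf_{i-2}-\sum_{i'}V_{(i')}f_{i-2-i'},\qquad f_0=f .
\end{equation}
Leading terms show that a reduced operator which annihilates $\mathcal S$ is zero. Principal symbols on $\cN$ then show that a product of two nonzero reduced operators cannot annihilate $\mathcal S$.

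Let $\delta=\p/\p\log s$. It preserves $\mathcal S$, and $\delta^2=0$ on $\mathcal S$. The reduced operator $[\delta,[\delta,F]]$ acts on $\mathcal S$ as $-2\delta F\delta$, whose square is zero. Hence $\delta F\delta=0$ on $\mathcal S$.

The leading term of $F\psi_f$ is $(2l+1)s^{-l}(\log s)^j\hat Bf$. As $F\psi_f\in\mathcal S$, we have $j=0$. Then $\delta F\delta=0$ means $\mathcal P\hat B\mathcal P=0$, so $\mathcal P=0$.

In \eqref{eq:frob} the factors $i(2l+1-i)$ are positive for $0<i\le2l$. If $l$ is not an integer, the principal part of $\mathcal P$ is therefore a nonzero multiple of $\Delta_t^{l+1/2}$. If $l$ is an integer and $V_{(2j-1)}$, $j\le l$, is the first nonzero odd coefficient, it is a nonzero multiple of $V_{(2j-1)}\Delta_t^{l-j}$. So $l$ is an integer, and \eqref{eq:locus} holds as a formal series. The odd coefficients are analytic, so it holds identically.

Finally, $\mathcal P=0$ gives $\delta=0$ on $\mathcal S$ at every generic point. So $[\delta,F]=0$ for every branch of $F$.
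\end{proof}

\section{Arrangements of Polar Lines}\label{sec:lines}

Fix a plane $P$ spanned by two polar directions. The polar hyperplanes with normals in $P$ meet $P_\C$ in \emph{polar lines}. These have real directions, so the angles between them are defined. A polar line is a \emph{wall} unless it is a double pole with positive real charge. By Lemma~\ref{lem:pole}, every wall is a mirror.

Put $f(\phi)=\cos\phi/\sin^3\phi$. This function is odd, has period $\pi$, and decreases on $(0,\pi)$. Suppose that the polar lines through a point are double poles with charges $g_j$ and angles $\phi_j$. The singular part of \eqref{eq:force} on the $i$-th line gives
\begin{equation}\label{eq:equil}
 \sum_{j\ne i}g_jf(\phi_i-\phi_j)=0 .
\end{equation}

\begin{lem}\label{lem:vertex}
Suppose that at least two polar lines pass through a point, and that their directions lie in a closed angle of size $\pi/2$. Then either they are two orthogonal lines, or they form a \emph{special triple}. This means that $\hbar=1$ and there are three lines, at angles $-\theta,0,\theta$ with $0<\theta<\pi/4$. The outer lines are not mirrors and have charge $2$. The middle line is a wall of charge $(\tan^4\theta-1)/4<0$.
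\end{lem}

\begin{proof}
Assume that they are not two orthogonal lines. Let the extreme angles be $\pm\theta_1$, with $\theta_1\le\pi/4$. The reflection in a line at a nonzero angle takes some other line out of $[-\theta_1,\theta_1]$ modulo $\pi$. So only a line at angle $0$ can be a mirror, and all the others have positive charges.

In \eqref{eq:force} on the line $\theta_1$, the singular terms of the positively charged lines have one sign. They do not all vanish unless a further line is present. So there is a wall at angle $0$, and it is a double pole with charge $g_0<0$. By reflection, the other lines have angles $\pm\theta_1,\dots,\pm\theta_r$, where $\theta_1>\dots>\theta_r>0$, and charges $g_1,\dots,g_r$.

If $r>1$, equation \eqref{eq:equil} on the lines $\theta_1$ and $\theta_r$ gives
\begin{align*}
 -g_0f(\theta_1)&\ge g_rf(\theta_1-\theta_r)>g_rf(\theta_1),\\
 -g_0f(\theta_r)&=g_rf(2\theta_r)+\sum_{j<r}g_j\bigl(f(\theta_j+\theta_r)-f(\theta_j-\theta_r)\bigr)<g_rf(\theta_r).
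\end{align*}
These inequalities contradict each other. So $r=1$ and $g_0f(\theta)+g_1f(2\theta)=0$, where $\theta=\theta_1$. This forces $\theta<\pi/4$.

Write $g_1=l(l+1)$. If $l\ge2$, the singular part of \eqref{eq:locus} for $j=2$ gives also $g_0f(\theta)\cot^2\theta+g_1f(2\theta)\cot^22\theta=0$. This is impossible, since $\cot\theta>\cot2\theta>0$. Hence $g_1=2$, and the value of $g_0$ follows.
\end{proof}

The \emph{trace} of the polar line $\alpha\cdot x=c$ is the real line $\alpha\cdot y=\im c$ in $P$. The traces form a locally finite arrangement, which avoids the origin and is symmetric about it. So the \emph{central cell}, which contains the origin, is a centrally symmetric convex polygon. Any two polar lines whose traces cross at $y$ meet at a point with imaginary part $y$.

\begin{lem}\label{lem:corner}
Any two walls are parallel or orthogonal; we call their directions horizontal and vertical. Every corner of a cell is of one of three kinds:
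\begin{enumerate}
\item acute;
\item right, with exactly two traces through its vertex;
\item obtuse, with exactly three traces through its vertex, every choice of polar lines over two of them belonging to a special triple.
\end{enumerate}
In particular, the two sides at an obtuse corner have opposite, finite, nonzero slopes. Its vertex is the unique highest or lowest point of the cell if the slopes are less than $1$ in modulus, and the unique leftmost or rightmost point otherwise.
\end{lem}

\begin{proof}
First consider the arrangement of walls alone, assuming that they are not all parallel. The walls through a point are permuted by their reflections, so they are equally spaced. If a cell of this arrangement has a corner of size at least $\pi/2$, then any two traces through its vertex are orthogonal. So there are no obtuse corners, and right corners are double points. The central cell is thus a rectangle. Extend two of its opposite sides. Each successive cell between them has two right corners and no obtuse one, so it is a rectangle or a half-strip. Hence every trace which crosses these sides is orthogonal to them. This proves the first claim.

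Now take a corner of size at least $\pi/2$ in the full arrangement. By Lemma~\ref{lem:vertex}, any two polar lines with different traces through its vertex are orthogonal or belong to a special triple. If no triple occurs, we are in case (2). Otherwise we may assume that there are traces at angles $0,\pm\theta$. No trace through the vertex is vertical, since all lie in an angle of size $\pi/2$. So every triple there has a horizontal wall. A fourth trace would be neither orthogonal to the trace at angle $\theta$ nor in a triple with it. So we are in case (3).
\end{proof}

\begin{lem}\label{lem:rect}
If the central cell has no obtuse corner, then any two polar lines are parallel or orthogonal.
\end{lem}

\begin{proof}
The central cell is a rectangle. Extend two opposite sides as above. If all the cells between them are rectangles or half-strips, we are done.

Otherwise, the first cell which is neither has an obtuse corner $\pt A$ on one of these lines, say on $\ell$. Choose the axes so that the wall at $\pt A$ is horizontal and $\ell$ rises to $\pt A$ from the lower left, with slope $\kappa=\tan\theta<1$. The two preceding vertices on $\ell$, first $\pt B'$ and then $\pt B$, are orthogonal double points.

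Consider the cell above the segment $\pt{BA}$. It has a right angle at $\pt B$, the angle $\theta$ at $\pt A$, and a side along the wall. The corner $\pt Y$ at the other end of this side is not obtuse. The remaining exterior angles add up to at most $\theta$, and they would give obtuse corners not allowed by Lemma~\ref{lem:corner}. So the cell is the triangle $\pt{BAY}$, and $\pt{YB}$ has slope $-1/\kappa$.

Take a point where polar lines over $\pt{YB}$ and $\pt{YA}$ meet. By the mirror symmetry, all the non-horizontal lines through it have slopes at least $1/\kappa$ in modulus. Apply \eqref{eq:equil} to the line of slope $-1/\kappa$. The horizontal wall has negative charge and gives a positive term. Every positively charged line also gives a positive term. So some other line is a wall, and it is vertical. Thus a vertical trace passes through $\pt Y$.

The cell above $\pt{B'B}$ has right angles at $\pt B'$ and $\pt B$. It has an acute angle at $\pt Y$, and $\pt Y$ is a leftmost point of it. Its side from $\pt B'$ parallel to $\pt{BY}$ must therefore end in an obtuse corner. Since $1/\kappa>1$, this corner is the unique leftmost point of the cell. This is a contradiction.
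\end{proof}

\begin{thrm}\label{thm:plane}
If $P$ contains two polar directions which are neighbours, then $\hbar=1$ and $\sum_{\gamma\in\cA\cap P}u_\gamma(\gamma\cdot x)$ is an exceptional potential.
\end{thrm}

\begin{proof}
By Lemma~\ref{lem:rect}, the central cell has an obtuse corner, so $\hbar=1$. We may assume that this corner is the highest point $\pt A$, with slopes $\pm\kappa$, $\kappa=\tan\theta<1$. Then $\pt A'=-\pt A$ is the lowest point. The horizontal walls at $\pt A$ and $\pt A'$ bound a strip, of height $h$ say.

\emph{The arrangement.} Follow the right boundary of the cell from $\pt A'$ to $\pt A$. Its direction turns from $\theta$ to $\pi-\theta$. An obtuse corner on it would have to be the rightmost point and have steep sides. It would then be preceded by another obtuse corner, which Lemma~\ref{lem:corner} forbids. Since the total turning is less than $\pi$, there is just one corner $\pt B$, of size $2\theta$. So the cell is a parallelogram.

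The obtuse angles at $\pt B$ must be divided by further traces, since a horizontal trace through $\pt B$ would cut the cell. A trace through $\pt B$ of slope less than $-\kappa$ would give a forbidden obtuse corner in the cell across $\pt{AB}$. One of slope greater than $\kappa$ would do the same in the cell across $\pt{A'B}$. So there is just one further trace, and it is vertical. For the same reason these two cells are right triangles. Hence the vertical trace through $\pt B$ meets the interior of the strip in no vertex except $\pt B$, and it meets the boundary in two orthogonal double points.

Call a direction \emph{slanted} if it is neither horizontal nor vertical. The reflections in two conjugate walls over the boundary of the strip generate a group which contains the vertical translation by $2ih$. So the derivative of each slanted wave is doubly periodic, and the wave is polar. The group takes every slanted trace to one that meets the vertical trace through $\pt B$ within the closed strip, hence to one through $\pt B$. Therefore there are only two slanted waves, in the directions $\alpha=(\sin\theta,\cos\theta)$ and $\beta=(\sin\theta,-\cos\theta)$. Put $s=\alpha\cdot x$ and $t=\beta\cdot x$.

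\emph{The slanted waves.} Let $\im s=\varrho$ on $\pt{AB}$. Then $0<\varrho<h\cos\theta$. The poles of $u_\alpha$ lie on the lines $\im s\equiv\pm\varrho\pmod{2h\cos\theta}$ and have charge $2$.

Let $c$ and $c'$ be poles with imaginary part $\varrho$. The lines $s=c$ and $s=c'$ meet a fixed polar line over the other side at $\pt A$ in two special triples. The product of the reflections in their walls shows that $c-c'$ is a period of $u_\alpha'$. Consequently
\[
 u_\alpha=2\wp(s-c)+2\wp(s-\bar c)+\mathrm{const},
\]
where $\wp$ has a real period and the period $2ih\cos\theta$. By \eqref{eq:force} and \eqref{eq:locus} with $j=1$, we have $\wp'(c-\bar c)=0$. So $2\varrho=h\cos\theta$, and $\pt A$ lies directly above the origin.

Thus $u_\alpha$ has a single pole modulo a rectangular lattice with imaginary period $2i\varrho$, and $u_\beta$ is its mirror image. After a dilation and a real translation, $u_\alpha=a^2+a'$ and $u_\beta=b^2+b'$ up to constants, in the notation of Sec.~\ref{sec:exc}.

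\emph{The two remaining waves.} Let $\varphi(s+t)$ and $\chi(s-t)$ be the differences between these waves and the corresponding terms of $v_+$. The potential $v_+$ satisfies \eqref{eq:force} on the lines $s=c$, $c\in iK'+\Lambda$; this is the $t$-derivative of \eqref{eq:Psi}. So
\[
 (1+\rho)\varphi'(c+t)+(1-\rho)\chi'(c-t)=0\qquad\text{for all }c\in iK'+\Lambda .
\]
Hence $\chi'$ is $2\Lambda$-periodic. Our strip is $|\im(s-t)|\le2K'$. The horizontal polar lines over it are the walls of the special triples over $\pt A$ and $\pt A'$. They are $s-t\in\pm2iK'+2K\Z$, with charge $(\tan^4\theta-1)/4$. The last term of \eqref{eq:exc} has the same poles and charges. So $\chi'$ is constant. By periodicity $\chi$ is constant, and then so is $\varphi$.
\end{proof}

We call such a plane \emph{exceptional}. It contains four directions of $\cA$, all polar. They are $\mathbf f$, $\mathbf e$ and $\mathbf f\pm\kappa\mathbf e$ up to length, where $\mathbf e,\mathbf f$ are orthonormal and $\kappa=\tan\theta$. The poles in the direction $\mathbf f$ have charge $(\kappa^4-1)/4$, and we call $\mathbf f$ \emph{negative}. The other charges are $(\kappa^{-4}-1)/4$, $2$ and $2$, all positive.

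\begin{lem}\label{lem:orth}
An exceptional plane $P$ is orthogonal to every polar direction outside it.
\end{lem}

\begin{proof}
An exceptional plane contains only one negative direction. So by Theorem~\ref{thm:plane}, any two negative directions are orthogonal.

Suppose that $\mathbf f$ has a polar neighbour outside $P$. Then $\mathbf f$ lies in a second exceptional plane, with directions $\mathbf e'$ and $\mathbf f\pm\kappa\mathbf e'$. The number $\kappa$ is the same, because it is determined by the charge. Since $\kappa<1$, the directions $\mathbf f+\kappa\mathbf e$ and $\mathbf f\pm\kappa\mathbf e'$ are neighbours. The negative direction of their plane is orthogonal to $\mathbf f$, so it is $\mathbf e\mp\mathbf e'$. The plane of the neighbours $\mathbf e$ and $\mathbf e+\mathbf e'$ then contains two negative directions, which is impossible.

So $\mathbf f$ is orthogonal to all polar directions outside $P$. If one of them is not orthogonal to $P$, it is a neighbour of $\mathbf f+\kappa\mathbf e$. The two span an exceptional plane with three directions outside $P$. This plane is then orthogonal to $\mathbf f$, although it contains $\mathbf f+\kappa\mathbf e$.
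\end{proof}

\section{Exclusion of Entire Waves}\label{sec:entire}

\begin{lem}\label{lem:mixed}
Suppose that a polar direction $\alpha$ has an entire neighbour $\beta$. Then the poles of $u_\alpha$ lie in a horizontal strip, none of them gives a mirror, and $\beta$ has an entire neighbour.
\end{lem}

\begin{proof}
The plane of $\alpha$ and $\beta$ is not exceptional, so all the neighbours of $\alpha$ in it are entire. In \eqref{eq:force} take a Fourier coefficient in $t$ to which $\beta$ contributes. We obtain an equation $\sum_\gamma a_\gamma e^{i\lambda_\gamma c}=0$, valid for all poles $c$, with distinct real $\lambda_\gamma$ and $a_\beta\ne0$. Its roots lie in a horizontal strip. It has at least three nonzero terms, because it holds for both $c$ and $\bar c\neq c$. Of two other directions in this plane, at least one is a neighbour of $\beta$.

Finally, if $c$ gave a mirror, so would $\bar c$. Then $u_\beta'$ would be doubly periodic and entire, which forces $u_\beta=0$.
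\end{proof}

The poles of the waves in an exceptional plane do not lie in a strip. By Lemmas~\ref{lem:orth} and~\ref{lem:mixed}, such a plane is therefore orthogonal to all other directions of $\cA$.

We need the Wiman--Valiron theorem \cite{Hayman}. Let $\varphi$ be a nonconstant entire function and fix $j$. Let $|z|\to\infty$ outside a set of finite logarithmic measure, with $|\varphi(z)|$ at least half the maximum of $|\varphi|$ on the circle through $z$. Then $(z\p_z)^j\varphi=\nu^j\varphi\,(1+o(1))$, where $\nu=\nu(|z|)\ge1$ is the central index. The same follows for a function holomorphic and unbounded outside a disc, by splitting its Laurent series.

\begin{thrm}\label{thm:entire}
There are no entire interacting directions.
\end{thrm}

\begin{proof}
Suppose that a connected class $\cA'$ of interacting directions contains an entire one, and let $E$ be its span. No two polar directions in $\cA'$ are neighbours. By Lemma~\ref{lem:mixed}, every direction in $\cA'$ has an entire neighbour, all poles satisfy $|\im c|<r_0-1$ for some $r_0$, and there are no mirrors. By Lemma~\ref{lem:pole}, $F$ is single-valued in $E_\C$.

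So $F$ is smooth and periodic on $\R^n+iy$ whenever $y\in E$ and $|\gamma\cdot y|>r_0$ for all $\gamma\in\cA'$. Its mean is constant on each of the finitely many components of this set of $y$.

\emph{Step 1: growth.} For $r>r_0$ put $h_\gamma(r)=\log\max_{|\im s|=r}|u_\gamma|$. This function is convex. Either it is bounded above, or its derivative exceeds a positive constant for large $r$. In the second case we call $\gamma$ \emph{growing}. Entire directions are growing.

A relation \eqref{eq:star} also holds for large $|\im s|$, with new finite exponential sums $S_\tau\ne0$ and $e$. Let $h(r)$ be the largest of the quantities $\log\max_{|\im s|=r}|U_\gamma|$. Then $h(r)\le2h(\lambda r)+Cr$ for large $r$, with $\lambda<1$. Hence $h$, the $h_\gamma$ and the $h_\gamma'$ are bounded above by powers of $r$.

\emph{Step 2: choice of $y$.} Take $\alpha\in\cA'$ and a sequence $r\to\infty$ along which $h_\alpha(r)=\max_\gamma h_\gamma(r)$. Let $R=r^\delta$ with a small $\delta>0$. Consider the points $y=r\alpha+z$ with $z\in E$, $|z|\le R$ and $\alpha\cdot z\ge0$. Put $\mu_\gamma=\exp h_\gamma(|\gamma\cdot y|)$.

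For $\gamma\ne\alpha$ we have $|\gamma\cdot y|\le\lambda'r$ with $\lambda'<1$, so $\mu_\gamma\le e^{-cr}\mu_\alpha$. If $\gamma\perp\alpha$, then $\log\mu_\gamma\le o(r)$ by Step 1, whereas an entire neighbour of $\alpha$ has $\log\mu_\gamma\ge cr$. So the second largest of the $\mu_\gamma$ is $\mu_\beta$ for a growing neighbour $\beta$ of $\alpha$. Choose its sign so that $\alpha\cdot\beta>0$. Then $\beta\cdot y>0$.

For any growing neighbour $\beta$ and any $\gamma\ne\beta$, we can move $z$ orthogonally to $\gamma$ so that $\log\mu_\beta$ changes at a rate bounded below. Thus $|\log\mu_\beta-\log\mu_\gamma|\le\sqrt R$ holds only on a fraction $O(R^{-1/2})$ of the half-ball. The strips $|\gamma\cdot y|\le r_0$ and the exceptional sets of the Wiman--Valiron theorem occupy a fraction $O(1/R)$. Choose $z$ outside all these sets, and pass to a subsequence on which $\beta$ is fixed.

Write $X\preceq Y$ if each $x$-derivative of each coefficient of $X$ is bounded on $\R^n+iy$ by $Y$ times a power of $r$. Put $\varepsilon=e^{-\sqrt R}$, which decays faster than any power of $r$. With $u=u_\alpha$ and $W=V-u$, Cauchy's estimates give
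\[
 u\preceq\mu_\alpha,\qquad W\preceq\mu_\beta,\qquad W-u_\beta\preceq\varepsilon\mu_\beta,\qquad 1\le\varepsilon\mu_\beta,\qquad \mu_\beta\le\varepsilon\mu_\alpha .
\]

\emph{Step 3: the leading terms of $F$.} Let $\av{X}$ be the average over $t\in\alpha^\perp$, and let $X^\circ=X-\av X$. Induction in \eqref{eq:rec}, using Lemma~\ref{lem:finite}, gives
\[
 F_j,\ G_j\preceq\mu_\alpha^{\lfloor j/2\rfloor},\qquad F_j^\circ,\ G_j^\circ\preceq\mu_\alpha^{\lfloor j/2\rfloor-1}\mu_\beta .
\]
Put $a_j=A_{2j}$ and $b_j=B_{2j}$. Write $p$ for $p_t$, and let $\mathcal D=p\cdot\p_t$.

Average the part of degree $d+1-2j$ of \eqref{eq:AB1}. Up to an error $\preceq\varepsilon\mu_\alpha^j$ we get $2p^2\av{b_j}'=2u\av{b_{j-1}}'+u'\av{b_{j-1}}$. By induction, with the same error,
\[
 (p^2)^j\av{b_j}=\frac{1\cdot3\cdots(2j-1)}{2\cdot4\cdots2j}\,u^j\,b_0 .
\]
Since $b_j=0$ for large $j$, we have $b_0=0$. Hence $b_j\preceq\varepsilon\mu_\alpha^j$. By \eqref{eq:AB2}, also $a_j\preceq\varepsilon\mu_\alpha^j$ for $j\ge1$.

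Now take the non-averaged parts of \eqref{eq:AB1} and \eqref{eq:AB2}. For $j\ge1$, up to errors $\preceq\varepsilon\mu_\alpha^{j-1}\mu_\beta$,
\begin{gather*}
 2\mathcal Da_j^\circ-2p^2(b_j^\circ)'+2u(b_{j-1}^\circ)'+u'b_{j-1}^\circ+\delta_{j1}(\beta\cdot\p_pm)\,u_\beta'=0,\\
 (a_j^\circ)'+\mathcal Db_j^\circ=0 .
\end{gather*}
Let $\mathcal RX=\p_s(2u\p_sX+u'X)$. Eliminating $a_j^\circ$ gives, with the same errors,
\begin{equation}\label{eq:chain}
 2(\mathcal D^2+p^2\p_s^2)\,b_j^\circ=\mathcal Rb_{j-1}^\circ+\delta_{j1}(\alpha\cdot\beta)(\beta\cdot\p_pm)\,u_\beta'' .
\end{equation}
As in Step 1 of Lemma~\ref{lem:pole}, $\beta\cdot\p_pm\ne0$.

\emph{Step 4: the contradiction.} Choose a null vector $p_0\perp\alpha$ with $\beta\cdot p_0\ne0$. Choose a line through $p_0$ on which $\beta\cdot\p_pm$ is not identically zero, and let $k$ be its order of vanishing at $p_0$. Expand \eqref{eq:chain} along this line. Denote the Taylor coefficients of $b_j^\circ$ by $b_j^{(i)}$.

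The operator $\mathcal D_0=p_0\cdot\p_t$ commutes with $\mathcal R$ and with all operators having constant coefficients. Call an expression at level $j$ negligible if some power of $\mathcal D_0$ makes it $\preceq\varepsilon\mu_\alpha^{j-1}\mu_\beta$. By induction on $i$ and $j$, the $b_j^{(i)}$ with $i<k$ are negligible. So is $(2\mathcal D_0^2)^jb_j^{(k)}-c\,\mathcal R^{j-1}u_\beta''$, where $c\ne0$ is a constant. For large $j$ we have $b_j=0$. Hence, for some fixed $J$ and $e$,
\begin{equation}\label{eq:small}
 \mathcal R^Ju_\beta^{(e)}\preceq\varepsilon\,\mu_\alpha^J\mu_\beta .
\end{equation}

Choose $x\in\R^n+iy$ at which $|u|=\mu_\alpha$ and $|u_\beta|=\mu_\beta$. This is possible because $\alpha$ and $\beta$ are independent. By the Wiman--Valiron theorem, at this point
\[
 u^{(j)}=(-i\nu_\alpha)^ju\,(1+o(1)),\qquad u_\beta^{(j)}=(-i\nu_\beta)^ju_\beta\,(1+o(1)),
\]
where $\nu_\alpha$ and $\nu_\beta$ are positive and bounded away from zero. Since $\alpha\cdot\beta>0$, the left side of \eqref{eq:small} is a sum, with positive coefficients, of products of $J$ derivatives of $u$ and one derivative of $u_\beta$. All the products have the same total order, so their arguments agree up to $o(1)$. The modulus of the sum is therefore at least a constant times $\mu_\alpha^J\mu_\beta$. This contradicts \eqref{eq:small}.
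\end{proof}

\section{Description of All Darboux Transforms}\label{sec:all}

Theorems~\ref{thm:plane} and~\ref{thm:entire}, together with Lemma~\ref{lem:orth}, give the following statement.

\begin{thrm}\label{thm:structure}
In \eqref{eq:decomp}, each direction of $\cA$ is either orthogonal to all the others or lies in an exceptional plane. Each exceptional plane is orthogonal to the directions of $\cA$ outside it. For $\hbar=0$ there are no exceptional planes.
\end{thrm}

To return from symmetries to transformations we need one more lemma.

\begin{lem}\label{lem:restrict}
Suppose that there is a Darboux transformation from $L$ to $L_1$, and let $\alpha$ be parallel to a vector of the dual lattice. Then the averages $u(s)$ and $\tilde u(s)$ of $V$ and $V_1$ over the hyperplanes $\alpha\cdot x=s$ are intertwined by a nonzero ordinary operator with periodic coefficients. In particular, $-\p_s^2+u$ and $-\p_s^2+\tilde u$ have the same spectrum on the line.
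\end{lem}

\begin{proof}
Take a periodic $M$, and reduce it modulo $L$ to degree at most one in $\p_{t_1}$. Expand it by the order in $\p_t$, as $M_0+M_1+\cdots$. The $M_j$ are homogeneous polynomials in $p_t$ whose coefficients are operators in $\p_s$.

The highest terms of \eqref{eq:main} give $p_t\cdot\p_tM_0\equiv0\pmod{p_t^2}$. By Fourier expansion, $M_0$ is independent of $t$. The next terms give
\[
 2p_t\cdot\p_tM_1+(\p_s^2-V_1)M_0-M_0(\p_s^2-V)\equiv0\pmod{p_t^2}.
\]
Average over $t$. Since $M_0$ is reduced, each of its coefficients intertwines $-\p_s^2+u$ and $-\p_s^2+\tilde u$. For all but finitely many eigenvalues, a nonzero coefficient is an isomorphism of the solution spaces which commutes with translation by the period. So the Floquet discriminants coincide.
\end{proof}

\begin{thrm}[Completeness of Wronskian formulae]\label{thm:complete}
Let $V$ and $V_1$ be real smooth potentials on $\R^n$, $n\ge3$, periodic with respect to a common lattice. Suppose that there is a Darboux transformation from $-\Delta+V$ to $-\Delta+V_1$. Then there are orthonormal coordinates, divided into single variables $s_i$, pairs $z_j$ and a remaining group $z$, such that
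\begin{align*}
 V&=\sum_iu_i(s_i)+\sum_jv_j(z_j)+W(z),\\
 V_1&=\sum_i\tilde u_i(s_i)+\sum_jv_j(z_j+a_j)+W(z).
\end{align*}
Any of the three groups may be empty. Each $\tilde u_i$ is a Wronskian transform of $u_i$, each $v_j$ is exceptional, and $a_j\in\R^2$. If the angle $\theta_j$ of $v_j$ is such that $\cot^2\theta_j$ is not an odd integer, then $v_j(z_j+a_j)$ is $v_j$ or its partner.

Conversely, let $V$ and $V_1$ have this form, with each $v_j(z_j+a_j)$ equal to $v_j$ or its partner. Then there is a Darboux transformation with $N=M$.

The same statements hold for $n=2$ for relations $ML=L_1M$ with $M\ne0$.
\end{thrm}

\begin{proof}
Take $M$ and $m$ as in Lemma~\ref{lem:periodic}. Theorem~\ref{thm:structure} applies to $V$ and to $V_1$, with the same principal symbol $m\bar m$ and hence the same subspaces $E_i$.

Let $M_1$ be the second homogeneous part of the symbol of $M$. Relation \eqref{eq:main} gives
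\[
 2p\cdot\p_xM_1\equiv(V_1-V)\,m\pmod{p^2}.
\]
So $V$ and $V_1$ have equal means, and $m$ vanishes on $\cN\cap q^\perp$ for each $q$ in the spectrum of $V_1-V$. If such a $q$ were in $E_i$, then $m\bar m$ would vanish on the orbit of $\cN\cap q^\perp$ under $SO(E_i)$. This orbit is Zariski dense in $\cN$. So the summands of $V$ and $V_1$ on the $E_i$ coincide, and we put them into $W$.

By Lemma~\ref{lem:restrict} and Theorem~\ref{thm:crum}, each wave of $V_1$ is a Wronskian transform of the wave of $V$ in the same direction, and it has the same spectrum. By Borg's theorem \cite{Borg}, a real periodic potential is constant if and only if its spectrum is a half-line. So $V$ and $V_1$ have the same set $\cA$, and therefore the same exceptional planes and angles $\theta_j$. The three band edges of a slanted wave determine its lattice. Hence the two exceptional potentials in one plane differ by a translation.

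Let $u$ be one of the two non-slanted waves in this plane, and let $\tilde u$ be its translate. The charge of $u$ is $l(l+1)$, where $2l+1=\tan^2\theta_j$ for the negative direction and $2l+1=\cot^2\theta_j$ for the other one. Suppose that a pole $c$ of $u$ is not a pole of $\tilde u$. The coefficients of an intertwiner are obtained by quadratures, so it continues to a punctured neighbourhood of $c$. Its variation around $c$ is an intertwiner of lower order. Repeating this, we find a nonzero single-valued intertwiner. For a generic eigenvalue it maps the solutions for $u$ injectively to holomorphic functions. So these solutions are single-valued at $c$, and $l$ is an integer.

Thus, if $\cot^2\theta_j$ is not an odd integer, the translation preserves the poles of both waves. In the coordinates of Sec.~\ref{sec:exc}, it moves $(s\pm t)/2$ by multiples of $K$. It therefore fixes $v_+$ or takes it to $v_-$.

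For the converse, multiply the operators given by Theorems~\ref{thm:crum} and~\ref{thm:exc}. The principal symbol of the product is a product of linear forms, so it is not a left multiple of $L$. For $n=2$, add a variable on which nothing depends. All the directions of $\cA$ then lie in the original plane.
\end{proof}

Call a potential \emph{separable} if, in some orthonormal coordinates, it is a sum of functions of two disjoint nonempty groups of the variables.

\begin{thrm}\label{thm:integrals}
Let $V$ be a real smooth potential on a flat torus of dimension $n\ge2$, and suppose that it is not separable.
\begin{enumerate}
\item Every first integral of $p^2+V$ which is polynomial in the momenta, with smooth coefficients on the torus, is a polynomial in $p^2+V$.
\item Every differential operator on the torus which commutes with $L=-\Delta+V$ is a polynomial in $L$, unless $n=2$ and $V$ is exceptional. In that case $M^*M$, with $M$ from Theorem~\ref{thm:exc}, commutes with $L$ and is not a polynomial in $L$.
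\end{enumerate}
\end{thrm}

\begin{proof}
The sign of $V$ is immaterial in (1). Suppose that $\{H,F\}=0$ and that $F$ is not a polynomial in $H$. The principal symbol $m$ of $F$ is independent of $x$. After subtracting a polynomial in $H$, we may assume that $m$ is not a constant multiple of a power of $p^2$.

Add a variable $x_0$ on which nothing depends. Then $F$ is a symmetry of $p_0^2+H$, and Theorem~\ref{thm:structure} applies in $\R^{n+1}$. Since $V$ is not separable, its spectrum spans $\R^n$ and lies in a single one of the mutually orthogonal blocks. If this block is an $E_i$, then $m$ is $SO(n)$-invariant, contrary to our assumption. It is not a line, since $n\ge2$. So it is an exceptional plane, and then $n=2$ and $\hbar=1$.

In this case $M^*M$ commutes with $L$ by Theorem~\ref{thm:exc}. Its principal symbol is $(\alpha\cdot p)^2(\beta\cdot p)^2$, which is not a multiple of $(p^2)^2$.
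\end{proof}

\section{Conclusions}

For real smooth periodic potentials, Wronskian formulae in separated variables account for all Darboux transforms, in every order and every dimension $n\ge3$, apart from the family \eqref{eq:exc}. In particular, a non-separable potential in three or more variables has no periodic Darboux transform, with the same lattice, other than itself. When no exceptional summand has $\cot^2\theta$ an odd integer, a relation $NL=L_1M$ at one energy level implies a relation $M'L=L_1M'$ at all levels.

Theorem~\ref{thm:complete} describes the pairs of potentials. It does not list all the operators $M$ for a given pair, since these can be composed with symmetries. One point about the pairs is left undecided. When $\cot^2\theta$ is an odd integer, our argument does not exclude further translations of an exceptional potential along the $x_1$-axis, and we have not determined whether they occur.

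The proof uses reality and smoothness to obtain the central cell. Without them, the Calogero--Moser systems give further transformations. It is natural to ask whether the theorem extends to bounded potentials that are not periodic.

\end{document}
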